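# The mean-field approximation for bosons beyond the Ehrenfest time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a Bose–Einstein condensate in $\mathbb R^d$, $d\ge2$, in the mean-field regime, in free space or in a non-resonant harmonic trap, with an arbitrary Schwartz interaction. For almost every sufficiently regular initial condensate, we prove the truncated Wigner approximation for polynomially long times. For all $t\le N^c$, and up to an error $N^{-1/12}$, the reduced density matrices are averages over Hartree solutions whose initial data carry Gaussian vacuum noise. The system is closed, and no dispersion, stability or smallness is assumed. The proof shows that the high-energy tail of the condensate records the history of the mean-field potential, which prevents different classical histories from interfering.

## 1. Introduction

We consider bosons in $\mathbb R^d$, $d\ge 2$, described on the symmetric Fock space over $L^2(\mathbb R^d)$ by
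$$H_N=\mathrm d\Gamma(h_0+V_0)+\frac1{2N}\iint w(x-y)\,a_x^*a_y^*a_ya_x\,dx\,dy,\qquad h_0=\tfrac12\Big(-\Delta+\sum_{j}\omega_j^2x_j^2\Big).\tag{1.1}$$
Here $\omega_j\ge0$, and $V_0,w$ are real Schwartz functions of any sign and size, with $w$ even. We evolve a condensate prepared in a coherent state,
$$\Psi_{N,t}=e^{-itH_N}e^{\sqrt N(a^*(\varphi)-a(\varphi))}\Omega .$$
Its reduced density matrices have the kernels
$$\gamma^{(k)}_{N,t}(x;y)=N^{-k}\langle\Psi_{N,t},a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\Psi_{N,t}\rangle .$$

For fixed $t$ it is classical [Hep74, GV79, RS09] that $\gamma^{(k)}_{N,t}\to|u_t\rangle\langle u_t|^{\otimes k}$, where $u_0=\varphi$ and
$$i\partial_tu_t=\big(h_0+V_0+w*|u_t|^2\big)u_t .\tag{1.2}$$
The general error bounds grow like $e^{Ct}$, so they are void after the *Ehrenfest time* $t\sim\log N$. Our starting point is the work of Lemm, Rademacher and Zhang [LRZ24]. They point out that this growth is probably unavoidable without assumptions on the Hartree dynamics, and they impose a dispersive estimate. We ask what remains of mean-field theory when no such assumption is made.

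### 1.1. First result: Statistical mean-field approximation for polynomial times

If (1.2) is chaotic, fluctuations of size $N^{-1/2}$ become macroscopic at the Ehrenfest time. A single Hartree solution is then not expected to describe the gas [BCL+11, HW16]. Physicists use instead the *truncated Wigner approximation* [S+98, SLC02]: add the vacuum noise $\zeta_N$ to the initial condensate, solve (1.2), and average. This discards the interference between different classical solutions, which can set in on the same logarithmic time scale [FND03, UR26].

We prove that the prescription is nevertheless correct for exponentially longer times:
$$\Big\|\gamma^{(k)}_{N,t}-\mathbb E\,|u_t\rangle\langle u_t|^{\otimes k}\Big\|_{\rm tr}\le CN^{-1/12},\qquad u_0=\varphi+\zeta_N,\qquad 0\le t\le N^c.\tag{1.3}$$
The Hamiltonian is exactly (1.1), and the many-body state is pure. The only hypothesis is a condition on $\varphi$ that does not involve $w$, $V_0$ or the Hartree flow.

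### 1.2. Second result: Almost every condensate records its own history

The condition says that $\varphi$ is a good probe: changing a time-dependent potential leaves a trace of at least polynomial size in the evolved wave function. We prove that it holds for almost every $\varphi$ in a weighted Sobolev space.

The reason is that a typical $\varphi$ has a faint tail of fast particles. These cross the bulk of the gas at all times and in all directions, and so they measure the X-ray transform of the mean-field potential. Two classical histories therefore cannot separate and later meet again.

### 1.3. Related literature on long-time approximations

To our knowledge, the previous results for mean-field bosons beyond logarithmic times all require a stable Hartree solution. Dispersion gives bounds that are uniform in time, for density matrices in Dietze–Lee [DL23] and in norm in Nam–Rademacher–Soffer [NRS25]. On the lattice, [LRZ24] improves the error outside a light cone. Benedikter–Boccato–Morellini [BBM26] obtain a linearly growing norm error around a stable stationary condensate on the torus.

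For *open* chaotic systems, Hernández–Ranard–Riedel [HRR23] proved that external noise with diffusion constant $\gg\hbar^{4/3}$ preserves the quantum–classical correspondence for polynomial times; see also [GHZ24]. Proposition 3.3 below is a discrete-time version of their argument. The idea that records suppress interference inside a closed system is old [GH93]. It was recently implemented in [PCRR26], for a model in which microscopic degrees of freedom decohere a collective variable.

Our main new step is to show that the closed system is *insensitive* to kicks much smaller than $N^{-1/2}$. By the argument of [HRR23], random kicks much larger than $N^{-2/3}$ make it classical. Kicks of an intermediate size thus let us compare the systems with parameters $N$ and $2N$. Iterating this comparison removes the kicks altogether.

We also borrow the following ideas.

- The interpolation in Proposition 3.2 is in the spirit of the polynomial method of [CGTH24].
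- The second result combines the high-velocity method of Enss–Weder [EW95] with a covering argument as in [HK99]. A related inverse problem is studied in [CR23].
- Exponential moment bounds like Lemma 2.1 appear in [GRD26].

### 1.4. Setup and assumptions

Let $S(\tau)$ be the diagonal matrix with entries $S_j(\tau)=\sin(\omega_j\tau)/\omega_j$, read as $\tau$ if $\omega_j=0$. We call the trap *non-resonant* if the following holds.

**(NR)** There are $c_0,b>0$ such that $\max_j|S_j(\tau)|\ge c_0|\tau|\langle\tau\rangle^{-b}$ for all $\tau\in\mathbb R$.

*Example 1.* (NR) holds if some $\omega_j$ vanishes, in particular without a harmonic trap.

*Example 2.* (NR) holds if $\omega_1/\omega_2$ is Diophantine, hence for almost every $\omega$. Indeed, if $|\sin\omega_j\tau|\le\epsilon$ for $j=1,2$, then $\omega_j\tau=\pi n_j+O(\epsilon)$ with integers $n_j$, and so $|n_1\omega_2-n_2\omega_1|\le C\epsilon$.

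Let $\Lambda=(1-\Delta+\sum_j\hat\omega_j^2x_j^2)^{1/2}$, where $\hat\omega_j=\omega_j$ if $\omega_j>0$ and $\hat\omega_j=1$ otherwise. Let $\Sigma^r$ be the space with norm $\|f\|_r=\|\Lambda^rf\|$. We fix integers
$$s\ge200d,\qquad m=40d.$$

Gaussian vectors $\zeta$ in $L^2$ are centered and phase invariant, and their covariance is $\mathbb E|\zeta\rangle\langle\zeta|$. The *vacuum noise* $\zeta_N$ has covariance
$$\tfrac12\min(N^{-1},\Lambda^{-s}).$$
On the modes with $\Lambda^s\le N$, the law of $\varphi+\zeta_N$ is exactly the Wigner distribution of $\Psi_{N,0}$. The higher modes are damped so that $\zeta_N\in L^2$.

For an integer $A\ge2$, let $\mathcal C_A$ be the set of real functions $F$ on $[0,A)\times\mathbb R^d$ that satisfy, on each strip $[j,j+1)\times\mathbb R^d$ separately,
$$|\partial_t^i\partial_x^\alpha F(t,x)|\le A\langle x\rangle^{-m},\qquad i\le m,\quad|\alpha|\le4s.$$
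Write $\tilde F(t)=e^{ith_0}F(t,\cdot)e^{-ith_0}$. Let $U_V(t,t')$ be the propagator of $\tilde V(t)$, and put $U_V(t)=U_V(t,0)$. The *response operator* is
$$\mathcal R(V,V',\Xi)=\int_0^AU_V(t)^*\,\tilde\Xi(t)\,U_{V'}(t)\,dt .$$
For $\Xi=V-V'$ one has $i\mathcal R=U_V(A)^*U_{V'}(A)-1$. The *probing condition* on $\varphi\in\Sigma^s$ reads as follows.

**(PC)** There is $q>0$ such that, for all sufficiently large integers $A$,
$$\|\mathcal R(V,V',\Xi)\varphi\|\ge A^{-q}\quad\text{for all }V,V',\Xi\in\mathcal C_A\text{ with }\sup|\Xi|\ge1/A.\tag{1.4}$$

### 1.5. Results

**Theorem 1.1** (Mean-field approximation beyond the Ehrenfest time). *Let $\varphi\in\Sigma^s$ satisfy (PC). There is $c=c(d,s,\omega,q)>0$ such that for all $w,V_0$ as above and all $k\ge1$ there is $C>0$ with*
$$\sup_{0\le t\le N^c}\Big\|\gamma^{(k)}_{N,t}-\mathbb E\,|u_t\rangle\langle u_t|^{\otimes k}\Big\|_{\rm tr}\le CN^{-1/12},\qquad N\ge1.$$
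*Here $u_t$ solves the Hartree equation (1.2) with $u_0=\varphi+\zeta_N$.*

The proof is given in Section 6. For the second result, let $\chi$ be the Gaussian vector with covariance $\Lambda^{-2(s+d+1)}$. It lies in $\Sigma^s$ almost surely, since $\Lambda^{-2d-2}$ is trace class.

**Theorem 1.2** (Almost every condensate is a probe). *Assume (NR). There is $q=q(d,s,\omega)$ with the following property. For every $\varphi_*\in\Sigma^s$ and $\epsilon>0$, almost surely, all the functions*
$$\varphi_*+\epsilon\chi+\psi,\qquad\psi\in\Sigma^{2s},$$
*satisfy (PC) with exponent $q$.*

The proof is given in Section 5. In particular, (1.3) holds on a subset of $\Sigma^s$ that is dense, prevalent in the sense of [HSY92], and independent of $w$ and $V_0$.

*Remark 1.1.*

(i) The tail may vanish as $N\to\infty$. The proof of Theorem 1.1 uses (1.4) for a single $A\ge N^c$, and otherwise only bounds on $\|\varphi\|_s$ and $1/\|\varphi\|$. The proof of Theorem 1.2 is uniform over $\|\psi\|_{2s}\le A^2$. Hence, under (NR) and for almost every $\chi$, (1.3) holds for $\varphi=\psi+N^{-c}\chi$ with *every* Schwartz function $\psi\ne0$.

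(ii) The exponent $c$ is small, and we have not optimized it. We do not treat singular interactions, fixed particle number, or condensates without a tail.

(iii) Theorem 3.1 below also applies to the Bose–Hubbard model on a finite box. We do not know how to verify its hypothesis there, because a lattice has no arbitrarily fast particles.

### 1.6. Organization of the paper

*Section 2* collects short-time and cutoff estimates. *Section 3* proves a quantum–classical comparison under a classical hypothesis that we call rigidity. *Section 4* derives rigidity from (PC). *Sections 5 and 6* prove Theorems 1.2 and 1.1. The two appendices prove the lemmas of Section 2.

In Sections 2.1, 2.2 and 3 and in Appendix A, constants depend only on the parameter $R$. In expressions $T^{\pm C}$ and $A^{\pm C}$, the exponent depends only on $d,s,\omega$ and, in Sections 4 and 6, on $q$. The integers $T$ and $A$ are taken large enough to absorb all other constants.

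## 2. Fluctuations around the Hartree evolution

### 2.1. Bounded mean-field systems

Let $\mathfrak h\cong\mathbb R^{2M}$ be a complex Hilbert space of dimension $M$, and let $B_R$ be its closed ball of radius $R\ge4$. Let $\mathsf v(t)$ and $\mathsf w(t)$ be self-adjoint one- and two-body operators, strongly continuous in $t$, of norm at most $R$. The parameter $\hbar\in(0,\frac12]$ plays the role of $1/N$.

Let $\mathcal U(t,t')$ be the Fock space propagator of $\sum_i\mathsf v_i+\hbar\sum_{i<j}\mathsf w_{ij}$. Let $\Phi_{t,t'}$ be the flow of
$$i\dot z=\partial_{\bar z}\big(\langle z,\mathsf vz\rangle+\tfrac12\langle z^{\otimes2},\mathsf wz^{\otimes2}\rangle\big).$$
This flow is symplectic and preserves $\|z\|$. For $|t-t'|\le1$, its first two derivatives are bounded by $C$ on $B_{2R}$.

Put $W(z)=e^{(a^*(z)-a(z))/\sqrt\hbar}$ and $|z\rangle=W(z)\Omega$. Then $\int|z\rangle\langle z|\,d\mu(z)=1$ with $d\mu=(\pi\hbar)^{-M}dz$. The *Husimi measure* of a state $\varrho$ is $\langle z|\varrho|z\rangle\,d\mu(z)$. The operator $W(\eta)$ translates it by $\eta$. The propagator $\mathcal U$ commutes with the number operator $\mathcal N$, so it does not change the law of $\|z\|$.

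For a real positive matrix $G$, let $\nu_{z,G}$ be the Gaussian measure on $\mathbb R^{2M}$ with mean $z$ and covariance matrix $\hbar G/4$. If $G$ is symplectic, this is the Wigner distribution of a pure Gaussian state $\varrho_{z,G}$, and $\varrho_{z,1}=|z\rangle\langle z|$. Let $\nu_\sigma$ be the centered Gaussian measure with variance $\sigma/4$ in each real direction. The Husimi measure is the Wigner distribution convolved with $\nu_\hbar$.

### 2.2. One time step

Let $0\le t-t'\le1$, $\mathcal U=\mathcal U(t,t')$, $\Phi=\Phi_{t,t'}$ and $z\in B_R$.

**Lemma 2.1.** *We have*
$$\big\|e^{c\min(\mathcal N,1/\hbar)}W(\Phi z)^*\mathcal U|z\rangle\big\|\le C,\tag{2.1}$$
$$|\langle z'|\mathcal U|z\rangle|\le Ce^{-c\|z'-\Phi z\|^2/\hbar},\qquad z'\in B_{2R}.\tag{2.2}$$
*The bound (2.1) also holds for $M=\infty$ and any $t-t'$, with constants depending on $t-t'$.*

**Lemma 2.2.** *Let $G$ be symplectic with $\kappa\le G\le1/\kappa$, and let $Y=\mathrm d\Phi(z)$. Then*
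$$\|\mathcal U\varrho_{z,G}\,\mathcal U^*-\varrho_{\Phi z,YGY^T}\|_{\rm tr}+\|\Phi_*\nu_{z,G}-\nu_{\Phi z,YGY^T}\|_{\rm TV}\le C\hbar^{1/2}(M/\kappa)^{3/2}.$$

These two lemmas are proved in Appendix A.

### 2.3. Interaction picture and energy cutoff

From now on we view (1.1) and (1.2) in the interaction picture of $h_0$. They then take the form of Section 2.1 with $M=\infty$. We fix
$$R=4+\|V_0\|_\infty+\|w\|_\infty+4\|\varphi\|+2/\|\varphi\|.$$

Let $P=\mathbb 1(\Lambda^s\le E)$. Compressing the one- and two-body operators to $\mathfrak h=\operatorname{Ran}P$ gives the *cutoff system*, for which $M\le CE^{2d/s}$. With $w_x=w(\cdot-x)$, its classical equation is
$$i\partial_tu=P\tilde V_uu,\qquad V_u(t,x)=V_0(x)+\langle u,\tilde w_x(t)u\rangle.\tag{2.3}$$
For $u\in B_R$, every $x$-derivative of $V_u$ is bounded uniformly in $u$, $t$ and $E$. We write $U^P_V$ for the propagator of $P\tilde VP$.

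**Lemma 2.3.** *Let $r$ be an integer with $|r|\le2s$. Let $t,t'\in[0,A]$ and $\sup_\tau\|V(\tau)\|_{C^{4s}}\le A$. Then, also for $P=1$,*
$$\|e^{ith_0}\|_{r\to r}+\|U_V^P(t,t')\|_{r\to r}\le A^C,\qquad\|\tilde F(t)\|_{r\to r}\le A^C\|F(t)\|_{C^{|r|}}.\tag{2.4}$$
*Moreover,*
$$\|U^P_V(t,t')Pf-U_V(t,t')f\|\le A^CE^{-1}\|f\|_s.\tag{2.5}$$

**Lemma 2.4.** *Let $1/R\le\|P\phi\|\le\|\phi\|\le R$ and $0\le t\le T$. The full evolution of $|\phi\rangle$ and the cutoff evolution of $|P\phi\rangle$ differ in norm by at most $T^C(\hbar E)^{-1}\|\phi\|_s$.*

These two lemmas are proved in Appendix B.

## 3. Phase-space estimate for rigid systems

We work in the setting of Section 2.1. Fix $t>0$ and put
$$n=\lceil t\rceil,\qquad t_j=\min(j,t),\qquad\mathcal U_j=\mathcal U(t_j,t_{j-1}),\qquad\Phi_j=\Phi_{t_j,t_{j-1}}.$$
The *defect* of a sequence $z=(z_0,\dots,z_n)$ is $D(z)=\sum_{j=1}^n\|z_j-\Phi_jz_{j-1}\|$.

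For $L\ge1$, we call $z_0$ *$L$-rigid* if any two sequences in $B_R$ with $z_0'=z_0$ and $z_n'=z_n$ satisfy
$$\max_j\|z_j-z_j'\|\le L\big(D(z)+D(z')\big).\tag{3.1}$$
Rigidity allows nearby orbits to separate exponentially fast. It only forbids them to meet again.

Let $\mathsf H(z_0)$ be the Husimi measure of $\mathcal U(t,0)|z_0\rangle$. Let $\mathsf C^\sigma(x_0)$ be the law of $x_n$ for the kicked chain $x_j=\Phi_jx_{j-1}+\eta_j$, where the $\eta_j$ are independent with law $\nu_\sigma$. The goal of this section is the following estimate.

**Theorem 3.1** (Phase-space estimate). *Let $z_0\in B_{R/2}$ be $L$-rigid and let $\hbar^{5/4}\le\sigma\le4\hbar^{5/4}$. Then*
$$\Big\|\mathsf H(z_0)-\nu_\hbar*\int\mathsf C^\sigma(z_0+y)\,d\nu_\hbar(y)\Big\|_{\rm TV}\le Cn^2M^{3/2}L\,\hbar^{1/8}\log(1/\hbar).$$

The quantum dynamics in this statement has no kicks. In the proof we compare both measures with the Husimi measure $\mathsf H^\eta(z_0)$ of the kicked state
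$$W(\eta_n)\mathcal U_n\cdots W(\eta_1)\mathcal U_1|z_0\rangle .$$

### 3.1. Insensitivity to small kicks

**Proposition 3.2.** *Let $z_0\in B_{R/2}$ be $L$-rigid. For all $\eta_1,\dots,\eta_n\in\mathfrak h$,*
$$\|\mathsf H^\eta(z_0)-\mathsf H(z_0)\|_{\rm TV}\le CnML\log(1/\hbar)\,\hbar^{-1/2}\sum_j\|\eta_j\|+Cn\sqrt{M\hbar}.$$

*Proof.* 1. Write $\eta_j=\theta_0e_j$ with $\theta_0\ge0$ and $\sum_j\|e_j\|=1$. Put $r=\sqrt\hbar/L$. We may assume $\theta_0\le r/2$, since otherwise the claim is trivial. Fix a measurable function $g$ with $|g|\le1$, and define
$$\mathcal A_\theta(z)=\prod_{j=1}^n\langle z_j|W(\theta e_j)\mathcal U_j|z_{j-1}\rangle,\qquad f(\theta)=\int g(z_n)\,\mathcal A_\theta(z)\,\overline{\mathcal A_{\bar\theta}(z')}\,d\mu^{\otimes(2n-1)}.$$
The integral runs over all pairs of sequences in $B_R$ that start at $z_0$ and have a common endpoint.

Let $\Pi=\int_{B_R}|z\rangle\langle z|\,d\mu$, so that $0\le\Pi\le1$. For real $\theta$, take the kicked state and insert $\Pi$ between consecutive steps. Then $f(\theta)$ is the integral of $g\mathbb 1_{B_R}$ against the Husimi measure of this vector. Hence
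$$|f(\theta)|\le1,\qquad\theta\in\mathbb R.\tag{3.2}$$

Now let $\theta\in[-1,1]$, and let $\Psi_j$ be the kicked state after $j$ steps, without insertions. Under its Husimi measure, $\|z\|$ is stochastically dominated by $\|z_0+y\|+1$ with $y\sim\nu_{2\hbar}$. Chebyshev's inequality gives
$$\|(1-\Pi)\Psi_j\|^2\le\langle\Psi_j,(1-\Pi)\Psi_j\rangle\le M\hbar .$$
Removing the insertions one at a time, we obtain
$$\Big|f(\theta)-\int g\,d\mathsf H^{\theta e}(z_0)\Big|\le Cn\sqrt{M\hbar}.\tag{3.3}$$

2. We continue $f$ to an entire function by using
$$W(\theta e)=e^{-\theta^2\|e\|^2/2\hbar}\,e^{\theta a^*(e)/\sqrt\hbar}\,e^{-\theta a(e)/\sqrt\hbar}.$$
This formula gives $\langle z|W(\theta e)=\lambda\,\langle z-\bar\theta e|$, where the scalar $\lambda$ satisfies
$$\hbar\log|\lambda|=(\operatorname{Im}\theta)^2\|e\|^2-2\operatorname{Im}\theta\,\operatorname{Im}\langle z,e\rangle.$$
The last term has opposite signs in $\mathcal A_\theta$ and $\mathcal A_{\bar\theta}$, so only the differences $z_j-z_j'$ enter the product. Put $D=D(z)+D(z')$. By (2.2) and the Cauchy–Schwarz inequality,
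$$|\mathcal A_\theta(z)\mathcal A_{\bar\theta}(z')|\le C^n\exp\frac1\hbar\Big(2|\theta|\max_j\|z_j-z'_j\|+C|\theta|^2-\frac{cD^2}n\Big).$$
We insert (3.1) and maximize over $D$. The right side is then at most $C^n\exp(CnL^2|\theta|^2/\hbar)$. Since $\mu(B_R)\le(R^2/\hbar)^M$, it follows that
$$|f(\theta)|\le e^B\quad\text{for }|\theta|\le r,\qquad B=CnM\log(1/\hbar)\ge1.\tag{3.4}$$

3. The bound (3.4) is exponentially large, but only its logarithm will matter. Apply the two-constants theorem in the upper and lower half-discs, using (3.2) on the diameter and (3.4) on the arc. It yields
$$\log|f(\theta)|\le CB|\operatorname{Im}\theta|/r,\qquad|\theta|\le3r/4 .$$
Thus $|f|\le C$ on every disc of radius $r/4B$ centered in $[-r/2,r/2]$. Cauchy's estimate gives $|f(\theta_0)-f(0)|\le CB\theta_0/r$. Combining this with (3.3) and taking the supremum over $g$ proves the claim. ∎

### 3.2. Random kicks make the dynamics classical

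**Proposition 3.3** (cf. [HRR23]). *Let $z_0\in B_{R/2}$ and $0<\kappa\le1$. Let the $\eta_j$ be independent with law $\nu_{\kappa\hbar}$, and put $\varepsilon=\hbar^{1/2}(M/\kappa)^{3/2}$. Then*
$$\Big\|\mathbb E\,\mathsf H^\eta(z_0)-\nu_\hbar*\int\mathsf C^{\kappa\hbar}(z_0+y)\,d\nu_\hbar(y)\Big\|_{\rm TV}\le Cn\varepsilon.$$

*Proof.* 1. Let $p(\lambda)=\min(\max(\lambda,\kappa),1/\kappa)$. Then $p(1/\lambda)=1/p(\lambda)$ and $p(\lambda)\le\lambda+\kappa$.

A positive matrix $G$ is symplectic exactly when $JGJ^{-1}=G^{-1}$, where $J$ is multiplication by $i$. Hence $p(G)$ is symplectic whenever $G$ is. It also satisfies $\kappa\le p(G)\le1/\kappa$ and $p(G)\le G+\kappa$.

An averaged kick convolves the Wigner distribution with $\nu_{\kappa\hbar}$. It therefore acts by
$$\nu_{x,G}\mapsto\nu_{x,G+\kappa}=\mathbb E\,\nu_{x+y,p(G)},\qquad\varrho_{x,G}\mapsto\mathbb E\,\varrho_{x+y,p(G)},\tag{3.5}$$
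where $y\sim\nu_{0,G+\kappa-p(G)}$.

2. Define a Markov chain, starting from $(x_0,G_0)=(z_0,1)$, by
$$\hat G_j=\mathrm d\Phi_j(x_{j-1})\,G_{j-1}\,\mathrm d\Phi_j(x_{j-1})^T,\qquad G_j=p(\hat G_j),\qquad x_j=\Phi_jx_{j-1}+y_j.$$
Here $y_j$ is drawn as in (3.5) with $G=\hat G_j$. We kill the chain when it leaves $B_R$. Before that, $\mathbb E\|y_j\|\le C(\hbar M/\kappa)^{1/2}\le C\varepsilon$. Since $\Phi_j$ preserves the norm, the chain is killed with probability at most $Cn\varepsilon$.

The quantum steps contract the trace norm, and the classical steps contract total variation. We apply Lemma 2.2 and (3.5) once in each step. This shows that the averaged kicked state is within $Cn\varepsilon$ of $\mathbb E\,\varrho_{x_n,G_n}$. Likewise, $\int\mathsf C^{\kappa\hbar}(z_0+y)\,d\nu_\hbar(y)$ is within $Cn\varepsilon$ of $\mathbb E\,\nu_{x_n,G_n}$. Passing to Husimi measures concludes the proof. ∎

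### 3.3. Proof of Theorem 3.1

Put $\kappa=\sigma/\hbar\in[\hbar^{1/4},4\hbar^{1/4}]$. We may assume $\kappa\le1$, since otherwise the bound is trivial. Average Proposition 3.2 over the kicks, using $\mathbb E\sum_j\|\eta_j\|\le n\sqrt{M\kappa\hbar}$, and add Proposition 3.3. ∎

## 4. Rigidity of the Hartree flow

We now verify (3.1) for the cutoff system, with a constant that is polynomial in time and independent of the cutoff.

**Theorem 4.1** (Rigidity). *Let $\varphi$ satisfy (PC). There is $C_1=C_1(d,s,\omega,q)$ such that the following holds for large $T$, all $0<t\le T$ and all $E\ge T^{C_1}$. Every $z_0\in\operatorname{Ran}P$ with $\|z_0-P\varphi\|\le T^{-C_1}$ is $T^{C_1+1}$-rigid.*

The difference $f=u-v$ of two solutions of (2.3) solves the real-linear equation
$$i\partial_tf=P\tilde V_uf+P\tilde\Xi v,\qquad\Xi(t,x)=\operatorname{Re}\langle f,\tilde w_x(t)(u+v)\rangle.\tag{4.1}$$
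To apply (PC), we need the potentials in this equation to lie in $\mathcal C_A$.

**Lemma 4.2.** *Let $n\le T$. Suppose that $u,v$ solve (2.3) and $f$ solves (4.1) on each interval $[j,j+1)$, $0\le j<n$, with*
$$u,v\in B_R,\qquad\|u\|_s+\|v\|_s\le T^{C_0},\qquad\|f(j)\|\le1 .$$
*Then $V_u,V_v,\Xi$, extended by zero, belong to $\mathcal C_A$ with $A=T^{C}$, where the integer $C$ depends only on $C_0,d,s$.*

*Proof of Theorem 4.1 assuming Lemma 4.2.* 1. Let $z,z'$ be as in (3.1). Put $D=D(z)+D(z')$ and $\rho=T^{-C_1}$.

Replacing the common endpoint by $\Phi_{n,t}z_n$ changes $D$ by a bounded factor, so we may assume $t=n$. If $D\ge\rho$, then (3.1) holds with $L=2R/\rho$. So let $D<\rho$.

2. For $\tau\in[j,j+1)$ put $u(\tau)=\Phi_{\tau,j}z_j$ and $v(\tau)=\Phi_{\tau,j}z'_j$. Let $f=u-v$ and $\Delta=\sup\|f\|$.

The function $f$ vanishes at times $0$ and $n$. It solves (4.1), apart from jumps of total size at most $D$. Duhamel's formula gives
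$$\Delta\le D+TR\sup|\Xi|,\qquad\Big\|\int_0^nU^P_{V_u}(\tau)^*P\tilde\Xi(\tau)v(\tau)\,d\tau\Big\|\le D.\tag{4.2}$$
If $\Delta\le2D$ we are done. Otherwise $\sup|\Xi|\ge\Delta/2TR$.

3. The jumps are small only in $L^2$, so we regularize. Between its jumps, $u$ solves the linear equation with potential $V_u$. Hence
$$\|u(\tau)-U^P_{V_u}(\tau)P\varphi\|\le2\rho,\tag{4.3}$$
and likewise for $v$. On $[j,j+1)$ define $u^\circ(\tau)=\Phi_{\tau,j}\big(U^P_{V_u}(j)P\varphi\big)$, and define $v^\circ$ in the same way. By (4.3), $\|u-u^\circ\|+\|v-v^\circ\|\le C\rho$. By (2.4), $\|u^\circ\|_s+\|v^\circ\|_s\le T^C$.

Let $(f^\circ,\Xi^\circ)$ solve (4.1) on $[j,j+1)$, with coefficients $u^\circ,v^\circ$ and with $f^\circ(j)=f(j)/\Delta$. Grönwall's inequality on intervals of length one gives
$$\sup|V_u-V_{u^\circ}|+\sup|V_v-V_{v^\circ}|+\sup|\Xi/\Delta-\Xi^\circ|\le C\rho.\tag{4.4}$$
By Lemma 4.2, the functions $V_{u^\circ},V_{v^\circ},\Xi^\circ$ lie in $\mathcal C_A$ for some $A=T^C\ge T^2$ that is independent of $C_1$. If $C_1\ge2$, then step 2 and (4.4) show that $\sup|\Xi^\circ|\ge1/A$.

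4. In the integral in (4.2), replace $\Xi$ by $\Delta\Xi^\circ$, $V_u$ by $V_{u^\circ}$, and $v$ by $U^P_{V_{v^\circ}}P\varphi$. By (4.3) and (4.4), this costs at most $A^C\rho\Delta$. Next remove $P$ by applying (2.5) to both propagators, which costs at most $A^CE^{-1}\Delta$. Now (PC) gives
$$A^{-q}\Delta\le\Delta\,\|\mathcal R(V_{u^\circ},V_{v^\circ},\Xi^\circ)\varphi\|\le D+A^C(\rho+E^{-1})\Delta .$$
For $C_1$ large, the last term is at most $\frac12A^{-q}\Delta$. Hence $\Delta\le2A^qD\le T^{C_1}D$, which proves (3.1). ∎

### 4.1. Proof of Lemma 4.2

A time derivative of $e^{\pm ith_0}$ costs two orders in the scale $\Sigma^r$. Moreover, $y\mapsto\langle x\rangle^m\partial^\alpha w(y-x)\langle y\rangle^{-m}$ has bounded derivatives, uniformly in $x$. Therefore (2.4) gives, for $r\ge0$ and $r+2i+m\le s$,
$$\|\partial_t^i\partial_x^\alpha\tilde w_x(t)g\|_r\le T^C\langle x\rangle^{-m}\|g\|_{r+2i+m}.\tag{4.5}$$

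We show by induction on $i\le m$ that
$$\|\partial_t^iu\|_{s-2i}+\|\partial_t^iv\|_{s-2i}+\|\partial_t^if\|_{-2i}\le T^C.\tag{4.6}$$
For $i=0$ this follows from the hypotheses and Grönwall's inequality on $[j,j+1)$.

Assume (4.6) up to order $i$. By the Leibniz rule, $\partial_t^i\partial_x^\alpha\Xi$ is a sum of real parts of terms
$$\big\langle\partial_t^{i_1}f,\ (\partial_t^{i_2}\partial_x^\alpha\tilde w_x)\,\partial_t^{i_3}(u+v)\big\rangle,\qquad i_1+i_2+i_3=i.$$
Since $2i+m\le3m\le s$, we may use (4.5) with $r=2i_1$. Each term is then at most $T^C\langle x\rangle^{-m}$. The same argument applies to $V_u$ and $V_v$.

With these bounds, differentiating (2.3) and (4.1) $i$ times and using (2.4) gives (4.6) at order $i+1$. The bounds obtained on the potentials for $i\le m$ are the assertion of the lemma. ∎

## 5. High-velocity estimates and Proof of Theorem 1.2

We first show that the response operator has many singular values that are not too small.

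**Lemma 5.1.** *Assume (NR). There is $C=C(d,s,\omega)$ such that the following holds. Let $V,V',\Xi\in\mathcal C_A$ with $\sup|\Xi|\ge1/A$, let $\mathcal R=\mathcal R(V,V',\Xi)$, and let $K\ge A^C$. Then there is a finite-rank orthogonal projection $Q$ such that:*

(a) *$\|\Lambda^rQ\|\le A^CK^r$ for all integers $|r|\le2s$;*

(b) *$Q\mathcal RQ$ has at least $A^{-C}K^{d-1}$ singular values that exceed $A^{-C}K^{-1}$.*

*Proof of Theorem 1.2 assuming Lemma 5.1.* Put $\varphi=\varphi_*+\epsilon\chi$. Let $K=A^{C_2}$ with $C_2$ large, and let $\delta=K^{-d-3}$. We take $A\ge1/\epsilon$.

1. We cover $\mathcal C_A$ in the norm $\sup_t\|F(t)\|_{C^s}$. Outside $|x|\le C(A/\delta)^{1/m}$, all relevant derivatives are smaller than $c\delta$. Inside, each $\partial_x^\alpha F$ with $|\alpha|\le s$ is determined to the same accuracy by its rounded Taylor polynomials of degree $m-1$ on a space-time grid of mesh $c(\delta/A)^{1/m}$.

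Thus the set of triples in (1.4) has a $\delta$-dense subset whose cardinality has logarithm at most
$$CA(A/\delta)^{(2d+1)/m}\log(A/\delta)\le A^CK^{(d-1)/2}.\tag{5.1}$$
Here we used $(d+3)(2d+1)<20d(d-1)$ for $d\ge2$.

2. Fix a triple in this subset, with response operator $\mathcal R^\flat$ and projection $Q$. By (a),
$$\Lambda^{-2(s+d+1)}\ge A^{-C}K^{-2(s+d+1)}Q .$$
By (b), the covariance of $\epsilon Q\mathcal R^\flat\chi$ therefore has at least $\ell_*=A^{-C}K^{d-1}$ eigenvalues that exceed $\beta^2$, where
$$\beta=A^{-C}K^{-s-d-2}.$$
The corresponding coordinates are independent complex Gaussians. Each lies in a given disc of radius $\beta/2$ with probability at most $1/4$. Hence
$$\mathbb P\big(\|Q\mathcal R^\flat\varphi\|\le\beta/2\big)\le4^{-\ell_*}.$$

For $C_2$ large, (5.1) shows that the union bound over the subset is summable in $A$. We apply the Borel–Cantelli lemma. Almost surely, for all large $A$, we have $\|\varphi\|_s\le A$, and $\|Q\mathcal R^\flat\varphi\|>\beta/2$ for every triple in the subset.

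3. Let $\mathcal R$ belong to an arbitrary triple in (1.4), and let $\mathcal R^\flat,Q$ belong to a $\delta$-close triple of the subset. By Duhamel's formula and (2.4), $\|\mathcal R-\mathcal R^\flat\|_{s\to s}\le A^C\delta$ and $\|\mathcal R\|_{2s\to2s}\le A^C$. Using (a) with $r=-s$ and $r=-2s$, we find for $\|\psi\|_{2s}\le A^2$ that
$$\|\mathcal R(\varphi+\psi)\|\ge\|Q\mathcal R^\flat\varphi\|-A^CK^{-s}\delta-A^CK^{-2s}.$$
For $C_2$ large, the right side is at least $\beta/4\ge A^{-q}$, with $q=q(d,s,\omega)$. ∎

### 5.1. Proof of Lemma 5.1

1. *A line along which $\Xi$ is visible.* Since $|\partial_t\Xi|\le A$, there is a time $t_*$ at distance at least $A^{-2}/4$ from the integers such that $F=\Xi(t_*,\cdot)$ has $\sup|F|\ge1/2A$. Also $|\hat F(k)|\le CA\langle k\rangle^{-d-1}$. Fourier inversion therefore yields a $k$ with $|\hat F(k)|\ge A^{-C}$.

Since $d\ge2$, we can choose a unit vector $\theta\perp k$. Put $X(y,\xi)=\int_{\mathbb R}F(y+\tau\xi)\,d\tau$. Then
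$$\hat F(k)=\int_{\theta^\perp}e^{-ik\cdot y}X(y,\theta)\,dy,\qquad|X(y,\theta)|\le CA\langle y\rangle^{1-m}\quad(y\in\theta^\perp).$$
So there is $y_0$ with $|y_0|\le A^C$ and $|X(y_0,\theta)|\ge A^{-C}$. For $|\xi|\ge\frac12$ we also have $|\nabla_yX|\le CA$ and $|\nabla_\xi X|\le CA\langle y\rangle$.

Fix a normalized $g_*$ whose Fourier transform is smooth and supported in the open unit ball. Put $g(y)=\ell^{-d/2}g_*((y-y_0)/\ell)$. If $\ell=A^{-C}$ is small enough, then
$$\Big|\int X(y,\xi)|g(y)|^2\,dy\Big|\ge A^{-C}\qquad\text{for }|\xi-\theta|\le\ell.\tag{5.2}$$

2. *The wave packets.* Let
$$\mathcal Z=\Big\{p\in\tfrac2\ell\mathbb Z^d:\ |p-K\theta|\le\ell K,\ \ \min_j|p_j|\ge\tfrac{\ell K}{2\sqrt d}\Big\}.$$
Then $\#\mathcal Z\ge A^{-C}K^d$. The functions $g_p=e^{ip\cdot x}g$, $p\in\mathcal Z$, have disjoint Fourier supports, contained in $\{K/4\le|\xi|\le3K\}$. So the vectors $e_p=e^{it_*h_0}g_p$ are orthonormal. Let $Q$ be the projection onto their span.

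By (2.4), it suffices to check (a) for the span of the $g_p$. For $r<0$ it follows from the location of the Fourier supports. For $r\ge0$ and $|\alpha|+|\alpha'|\le r$, the functions $x^\alpha\partial^{\alpha'}g_p$ are mutually orthogonal and have norm at most $A^CK^r$. This proves (a).

3. *Born approximation.* Write $t=t_*+\tau$ and $g^\tau=e^{-i\tau h_0}g$. Since $h_0$ is quadratic,
$$|e^{-i\tau h_0}g_p|(x)=|g^\tau|(x-S(\tau)p).$$
For $|\tau|\le A$, condition (NR) gives $|S(\tau)p|\ge A^{-C}K|\tau|$, and (2.4) gives $\|\langle x\rangle^mg^\tau\|\le A^C$. Hence every $F'\in\mathcal C_A$ satisfies
$$\|\tilde F'(t)e_p\|\le A^C\langle K\tau\rangle^{-m},\qquad\int_0^A\|\tilde F'(t)e_p\|\,dt\le A^CK^{-1}.\tag{5.3}$$
By Duhamel's formula, $\|U_V(t)e_p-e_p\|\le A^CK^{-1}$, and the same holds for $V'$. Using (5.3) once more,
$$\langle e_p,\mathcal Re_p\rangle=\iint\Xi\big(t_*+\tau,\,y+S(\tau)p\big)\,|g^\tau(y)|^2\,dy\,d\tau+O(A^CK^{-2}).$$

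We compare this integral with $\iint F(y+\tau p)|g(y)|^2\,dy\,d\tau$. In both, the region $|\tau|>K^{-3/4}$ contributes $O(A^CK^{-2})$, by the decay in (5.3).

For $|\tau|\le K^{-3/4}$, the time $t_*+\tau$ stays in one strip. There we replace $\Xi(t_*+\tau,\cdot)$ by $F$, $g^\tau$ by $g$, and $S(\tau)p$ by $\tau p$. This changes the $y$-integral by at most $A^C(|\tau|+K|\tau|^3)\le 2A^CK^{-3/4}$. Thus
$$\langle e_p,\mathcal Re_p\rangle=\frac1K\int X(y,p/K)\,|g(y)|^2\,dy+O(A^CK^{-3/2}).$$
By (5.2), we obtain $|\langle e_p,\mathcal Re_p\rangle|\ge\lambda:=A^{-C}K^{-1}$ once $K$ exceeds a large power of $A$.

4. *Counting.* The singular values of $Q\mathcal RQ$ sum to at least $\lambda\,\#\mathcal Z$, and each is at most $A^2$. So at least $\lambda\,\#\mathcal Z/2A^2$ of them exceed $\lambda/2$. This proves (b). ∎

## 6. Convergence of reduced densities and Proof of Theorem 1.1

Let $N$ be large, $T=\lceil N^c\rceil$ with $c$ small, and $0<t\le T$. Fix a $k$-particle operator $O$ with $\|O\|\le1$, and put $o(z)=\langle z^{\otimes k},Oz^{\otimes k}\rangle$.

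Let $F_\hbar(\phi)=\operatorname{Tr}O\gamma^{(k)}_{1/\hbar,t}$ for the initial condensate $\phi$, in the interaction picture and without cutoff. The next lemma halves $\hbar$ and moves the lost vacuum fluctuations into the initial datum.

**Lemma 6.1.** *Let $\hbar\le1/N$, and let $\xi$ be Gaussian with covariance*
$$\tfrac12\big(\min(\hbar,\Lambda^{-s})-\min(\hbar/2,\Lambda^{-s})\big).\tag{6.1}$$
*Then $\mathbb P(\|\xi\|>\hbar^{0.45})\le C\hbar^{0.16}$. If $\|\phi-\varphi\|\le N^{-0.4}$ and $\|\phi\|_s\le\hbar^{-0.6}$, then*
$$\Big|F_\hbar(\phi)-\mathbb E\big[\mathbb 1(\|\xi\|\le\hbar^{0.45})\,F_{\hbar/2}(\phi+\xi)\big]\Big|\le T^C\hbar^{0.09}.$$

*Proof of Theorem 1.1 assuming Lemma 6.1.* Let $\hbar_j=2^{-j}/N$ for $j\ge0$. Let $\xi_j$ be independent, with covariance (6.1) at $\hbar=\hbar_j$. The covariances telescope, so $\sum_j\xi_j$ has the law of $\zeta_N$.

Put $\phi_j=\varphi+\sum_{i<j}\xi_i$. Let $\mathcal E_j$ be the event that $\|\xi_i\|\le\hbar_i^{0.45}$ for all $i<j$. The vector $\xi_i$ lives on the modes $\Lambda^s\le2/\hbar_i$. Hence, on $\mathcal E_j$,
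$$\|\phi_j-\varphi\|\le N^{-0.4},\qquad\|\phi_j\|_s\le\|\varphi\|_s+\sum_{i<j}2\hbar_i^{-0.55}\le\hbar_j^{-0.6}.$$
Iterating Lemma 6.1 and summing the geometric series, we get for every $j$
$$\big|F_{1/N}(\varphi)-\mathbb E[\mathbb 1_{\mathcal E_j}F_{\hbar_j}(\phi_j)]\big|\le T^CN^{-0.09}.$$

Now let $j\to\infty$ *with $N$ and $t$ fixed*. The usual fixed-time mean-field limit holds uniformly on bounded subsets of $L^2$. This also follows from (2.1) with $M=\infty$, because all moments of $\hbar\mathcal N$ are bounded. Since the Hartree flow is continuous on $L^2$, the expectation converges to $\mathbb E[\mathbb 1_{\mathcal E_\infty}o(e^{ith_0}u_t)]$.

We have $\mathbb P(\mathcal E_\infty^c)\le CN^{-0.16}$. By Hölder's inequality, dropping the indicator costs at most $CN^{-0.1}$. Finally, choose $c$ so small that $T^CN^{-0.09}\le N^{-1/12}$, and take the supremum over $O$. ∎

### 6.1. Proof of Lemma 6.1

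We use the cutoff system with
$$P=\mathbb 1(\Lambda^s\le\hbar^{-2}),\qquad M\le C\hbar^{-4d/s}\le C\hbar^{-1/50},\qquad\sigma=\hbar^{5/4}.$$
By its fourth moment, any Gaussian vector $y\in\operatorname{Ran}P$ with covariance at most $\hbar$ satisfies
$$\mathbb P(\|y\|>\hbar^{0.45})\le CM^2\hbar^{0.2}\le C\hbar^{0.16}.\tag{6.2}$$
This gives the first claim.

Let $o_R$ be $o$ times a radial Lipschitz cutoff that equals $1$ on $B_R$ and vanishes outside $B_{2R}$. Put $\Theta(z)=\int o_R\,d\mathsf C^\sigma(z)$.

1. *Reduction to the kicked chain.* Let $(\hbar',\phi')$ be either $(\hbar,\phi)$, or $(\hbar/2,\phi+\xi)$ with $\|\xi\|\le\hbar^{0.45}$. We claim that, with the same $\Theta$ in both cases,
$$F_{\hbar'}(\phi')=\int\Theta(P\phi'+y)\,d\nu_{\hbar'}(y)+O(T^C\hbar^{0.09}).\tag{6.3}$$

The observable commutes with $\mathcal N$ and is bounded by $(\hbar'\mathcal N)^k$. So by Lemma 2.4, passing to the cutoff system costs at most $T^C\hbar^{0.4}$.

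In the cutoff system, $\int o(z)|z\rangle\langle z|\,d\mu$ is the anti-normally ordered version of the observable. Normal ordering it produces additional terms with $i\ge1$ contractions. Each carries a factor $(\hbar')^i$ and a partial trace of $O$ of norm at most $M^i$. Hence the expectation of the observable equals $\int o\,d\mathsf H(P\phi')+O(M\hbar)$.

Under $\mathsf H(P\phi')$, the norm $\|z\|$ has the law of $\|P\phi'+y\|$ with $y\sim\nu_{2\hbar'}$. Replacing $o$ by $o_R$ thus costs $O(M\hbar)$.

For small $c$, Theorem 4.1 shows that $P\phi'$ is $T^C$-rigid. Theorem 3.1 applies with our $\sigma$ for both values of $\hbar'$. Its error is at most
$$T^C\hbar^{1/8-3/100}\log(1/\hbar)\le T^C\hbar^{0.09}.$$
Removing the final convolution costs $O(\sqrt{M\hbar})$, as $o_R$ is Lipschitz. This proves (6.3).

2. *Noise in the high modes is irrelevant.* Let $P_1=\mathbb 1(\Lambda^s\le1/\hbar)$. We claim that, for $y\in\operatorname{Ran}P$ with $\|y\|\le\hbar^{0.45}$,
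$$|\Theta(P\phi+y)-\Theta(P\phi+P_1y)|\le T^C\hbar^{0.16}.\tag{6.4}$$

Let $u$ be the kicked solution of (2.3) that starts at $P\phi+y$. Split it as
$$u=u'+u'',\qquad u''(\tau)=U^P_{V_u}(\tau)(1-P_1)y .$$
Then $u'$ starts at $P\phi+P_1y$, receives the same kicks, and solves $i\partial_\tau u'=P\tilde V_uu'$ between them.

As long as all previous kicks have norm at most $\hbar^{0.45}$, we have $u'=U^P_{V_u}P\phi+O(T\hbar^{0.45})$. By (2.4) we also have $\|u''\|_{-s}\le T^C\hbar^{1.45}$. Consequently
$$|V_u-V_{u'}|\le2|\langle u',\tilde w_xu''\rangle|+C\|u''\|^2\le T^C\big(\|\phi\|_s\hbar^{1.45}+\hbar^{0.9}\big)\le T^C\hbar^{0.85}.$$
Grönwall's inequality over one step now shows that
$$u'(t_j)=\Phi_ju'(t_{j-1})+e_j+\eta_j,\qquad\|e_j\|\le T^C\hbar^{0.85},$$
where $e_j$ depends only on $\eta_1,\dots,\eta_{j-1}$. After a kick larger than $\hbar^{0.45}$ we redefine $e_j=0$. By (6.2), this alters the chain with probability at most $CT\hbar^{0.16}$.

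Given the past, $\eta_j+e_j$ is a shifted Gaussian. By the chain rule, the law of $(\eta_j+e_j)_j$ has relative entropy at most $2n\sup_j\|e_j\|^2/\sigma$ with respect to the law of $(\eta_j)_j$. Pinsker's inequality then shows that the law of $u'(t)$ is within $T^C\hbar^{0.16}$ of $\mathsf C^\sigma(P\phi+P_1y)$ in total variation. Since $\|u''\|\le\hbar^{0.45}$ and $o_R$ is bounded and Lipschitz, (6.4) follows.

3. *Conclusion.* By (6.2)–(6.4), up to errors $T^C\hbar^{0.09}$, the two quantities in the lemma equal
$$\mathbb E\,\Theta(P\phi+P_1y)\quad\text{and}\quad\mathbb E\,\Theta\big(P\phi+P_1(\xi+y')\big),$$
where $y\sim\nu_\hbar$, and $y'\sim\nu_{\hbar/2}$ is independent of $\xi$. On $\operatorname{Ran}P_1$, the covariance (6.1) equals $\hbar/4$. So both $P_1y$ and $P_1(\xi+y')$ are Gaussian with covariance $\frac\hbar2P_1$, and the two expectations coincide. ∎

## Appendix A. Proofs of Lemmas 2.1 and 2.2

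We use the standard fluctuation dynamics [Hep74, RS09]. Up to a phase, $W(\Phi_{t,t'}z)^*\mathcal U(t,t')W(z)$ has the generator
$$\mathcal L=\mathbb H+\sqrt\hbar\,\mathcal L_3+\hbar\,\mathcal L_4 .$$
The quadratic operator $\mathbb H$ implements the linearized flow. The part of $\mathbb H$ that changes the particle number is bounded by $C(\mathcal N+1)$. The terms $\mathcal L_3$ and $\mathcal L_4$ are bounded by $C(\mathcal N+1)^{3/2}$ and $C\mathcal N^2$, and $\mathcal L_4$ commutes with $\mathcal N$. These bounds use only $\|\mathsf w\|$ and $\|z\|$, so they are independent of $M$.

**Proof of Lemma 2.1.** Let $\mathcal M=\min(\mathcal N,1/\hbar)$ and $0<\lambda\le1$. The operator $e^{\lambda\mathcal M}\mathcal Le^{-\lambda\mathcal M}-\mathcal L$ only connects sectors $l<l'\le l+2$ with $l<1/\hbar$. For such $l$ we have $\sqrt\hbar\,(l+1)^{3/2}\le C(l+1)$. So the quadratic form of this operator is bounded by $C\lambda(\mathcal M+1)$.

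For the fluctuation vector $\psi_t$, it follows that
$$\frac d{dt}\|e^{\lambda(t)\mathcal M}\psi_t\|^2\le2\big\langle e^{\lambda\mathcal M}\psi_t,\big((\dot\lambda+C\lambda)\mathcal M+C\big)e^{\lambda\mathcal M}\psi_t\big\rangle.$$
The choice $\lambda(t)=e^{-C(t-t')}$ gives (2.1), for any time interval.

Put $y=z'-\Phi z$. By (2.1), $|\langle z'|\mathcal U|z\rangle|\le C\|e^{-c\mathcal M}|y\rangle\|$. In the state $|y\rangle$, the number $\mathcal N$ is Poisson with mean $\|y\|^2/\hbar$. Hence
$$\|e^{-c\mathcal M}|y\rangle\|^2\le e^{-(1-e^{-2c})\|y\|^2/\hbar}+e^{-2c/\hbar}.$$
Since $\|y\|\le3R$, this gives (2.2). ∎

**Proof of Lemma 2.2.** We may assume $\varepsilon=\hbar^{1/2}(M/\kappa)^{3/2}\le1$.

Under $\mathbb H$, the state $\varrho_{0,G}$ evolves into $\varrho_{0,YGY^T}$ through Gaussian states with $\langle\mathcal N\rangle\le CM/\kappa$. By Wick's theorem, these states satisfy $\langle(\mathcal N+1)^j\rangle\le C(M/\kappa)^j$ for $j\le4$. Duhamel's formula then bounds the trace norm by
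$$C\sqrt\hbar\,(M/\kappa)^{3/2}+C\hbar\,(M/\kappa)^2\le C\varepsilon .$$

For the classical bound, write $\Phi(z+y)=\Phi z+Y(y+r(y))$. Then $\|r(y)\|\le C\|y\|^2$. For $\|y\|\le1$ this is Taylor's theorem, and for $\|y\|>1$ it follows from conservation of the norm.

Let $\nu=\nu_{z,G}$, and let $\nu'$ be the pull-back of $\nu_{\Phi z,YGY^T}$ under $\Phi$. Since $\Phi$ preserves volume, the density of $\nu'$ at $z+y$ equals the density of $\nu$ at $z+y+r(y)$. Therefore, with $y\sim\nu_{0,G}$,
$$\|\nu-\nu'\|_{\rm TV}\le2\int\Big|\log\frac{d\nu}{d\nu'}\Big|\,d\nu\le\frac C\hbar\,\mathbb E\big[\|G^{-1}y\|\,\|y\|^2+\kappa^{-1}\|y\|^4\big].$$
Both $y$ and $G^{-1}y$ are Gaussian with second moment at most $\hbar M/\kappa$. So the right side is at most $C(\varepsilon+\varepsilon^2)$. ∎

## Appendix B. Proofs of Lemmas 2.3 and 2.4

**Proof of Lemma 2.3.** By duality we may take $r\ge0$. Let $Z$ denote any of the operators $x_j$ and $-i\partial_j$. The norm $\|f\|_r$ is equivalent to the sum of $\|Z_1\cdots Z_lf\|$ over all words of length $l\le r$.

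Conjugation by $e^{ith_0}$ maps each $Z$ to a linear combination of such operators, with coefficients $O(\langle t\rangle)$. This gives the bounds on $e^{ith_0}$ and $\tilde F$. It also shows that $[Z,\tilde V]$ is a combination of the $\widetilde{\partial_jV}$, with coefficients $O(\langle t\rangle)$.

The operator $\Lambda^{2r}$ is a combination of words of length at most $2r$. So $[\tilde V,\Lambda^{2r}]$ is a sum of words with at most $2r-1$ letters $Z$ and one factor $\widetilde{\partial^\alpha V}$. By further commutations we can arrange that at most $r$ letters stand to the left of this factor and at most $r-1$ to its right, with $|\alpha|\le2r$. Hence
$$|\langle f,[\tilde V,\Lambda^{2r}]f\rangle|\le A^C\|f\|_r\|f\|_{r-1}.\tag{B.1}$$

Since $P$ commutes with $\Lambda$, the function $f_t=U^P_V(t,t')f$ satisfies $\big|\frac d{dt}\|f_t\|_r\big|\le A^C\|f_t\|_{r-1}$. Induction on $r$ gives (2.4), uniformly in $E$. The case $P=1$ follows by letting $E\to\infty$.

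Finally, (2.5) follows from Duhamel's formula, (2.4), and the bound $\|(1-P)g\|\le E^{-1}\|g\|_s$. ∎

**Proof of Lemma 2.4.** The initial states differ by at most $\hbar^{-1/2}\|(1-P)\phi\|$.

Let $\psi_l(t)$ be the $l$-particle component of the cutoff evolution, and let $\Lambda_1$ act on the first particle. The bounds (B.1) and (2.4) also apply to the pair potential $\tilde w_{1j}$. To see this, undo the conjugation by $e^{ith_0}$ in the $j$-th variable and treat $x_j$ as a parameter. The same induction as above gives
$$\|\Lambda_1^s\psi_l(t)\|\le T^C(1+\hbar l)^s\,\|\psi_l(0)\|\,\frac{\|\phi\|_s}{\|P\phi\|}.$$

The full and the cutoff generator differ on $\psi_l$ by
$$\sum_i(1-P_i)\tilde V_{0,i}\psi_l+\hbar\sum_{i<j}(1-P_iP_j)\tilde w_{ij}\psi_l .$$
By symmetry, this has norm at most $T^C\,l(1+\hbar l)E^{-1}\|\Lambda_1^s\psi_l\|$. We apply Duhamel's formula in each sector and sum the squares. The weights $\|\psi_l(0)\|^2$ are Poisson with mean at most $R^2/\hbar$, which gives the claim. ∎
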